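\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\parskip \medskipamount
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Ra}{\mathcal{R}}
\newcommand{\dpsi}{\dim_{\Psi,H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{\bf Dimension of graphs and images with variable drift:\\ Weierstrass functions, random signs and projections}
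\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Peres and Sousi determined the Hausdorff dimension of the graph and the image of $X+f$, where $X$ is a fractional Brownian motion and $f$ is any Borel function. We show that their formulas need very little randomness. For every Borel drift and every Borel set of times, they hold when $X$ is almost any translate of a fixed Weierstrass function with integer base, and when $X$ is a lacunary series with random signs. The translation may be sampled from any non-atomic self-similar or Ahlfors regular measure, however small its dimension. The same general theorem shows that Marstrand's projection theorem, and its restricted version along the moment curve, hold almost everywhere with respect to these measures. In particular, Marstrand's theorem holds for almost every slope in the middle-thirds Cantor set. The proof replaces the energy method by a martingale argument.
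\newline
MSC 2020 \emph{subject classifications.} Primary 28A78, 28A80; secondary 60G17.
\end{abstract}

\section{Introduction}

Let $X$ be a fractional Brownian motion in $\R^d$ of Hurst index $H$, let $f:[0,1]\to\R^d$ be a Borel function and let $A\subseteq[0,1]$ be a Borel set. Write $\Gr_A(f)$ for the graph of $f$ over $A$, $\Ra_A(f)$ for the image $f(A)$, and $\dim$ for Hausdorff dimension. Peres and Sousi~\cite{PS} proved that almost surely
\begin{equation}\label{eq:PS}
\dim\Gr_A(X+f)=\min\{\alpha/H,\ \alpha+d(1-H)\},\qquad \dim\Ra_A(X+f)=\min\{\alpha/H,\ d\},
\end{equation}
where $\alpha$ is the parabolic dimension of $\Gr_A(f)$, recalled below. The upper bounds use only the H\"older continuity of $X$. The lower bounds rest on the Gaussian density of its increments. This leaves three questions, and we answer all of them in the affirmative.
\begin{enumerate}
\item The Weierstrass function is the deterministic counterpart of fractional Brownian motion. Does \eqref{eq:PS} hold for almost every translate of this single function?
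\item Can \eqref{eq:PS} hold for a process all of whose increments have singular laws?
\item For $H=d=1$ and $X(t)=\theta t$, the second formula is Marstrand's projection theorem. Does it remain true when $\theta$ is sampled from a singular measure, such as the Cantor--Lebesgue measure?
\end{enumerate}

\begin{definition}
Let $0<H\le1$. A \emph{box of size $r$} in $\R^N\times\R^d$ is the product of a cube of side $r$ and a cube of side $r^H$. The \emph{parabolic dimension} $\dpsi(E)$ is the infimum of those $\beta>0$ for which $E$ can be covered by boxes of sizes $r_j$ with $\sum_j r_j^\beta$ arbitrarily small. In \eqref{eq:PS}, $\alpha=\dpsi(\Gr_A(f))$.
\end{definition}

Let $\M$ be the class of compactly supported probability measures $\nu$ on $\R$ of one of the following two kinds.
\begin{itemize}
\item $\nu$ is self-similar and not a point mass. Arbitrary weights and overlaps are allowed.
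\item $\nu$ is Ahlfors regular: for some $u>0$, $\nu([x-r,x+r])$ is comparable to $r^u$ for all $x$ in the support and $r\le1$.
\end{itemize}
Lebesgue measure on $[0,1]$ belongs to $\M$, and so do measures of arbitrarily small dimension.

\begin{theorem}\label{thm:W}
Let $b\ge2$ be an integer, $0<H<1$, and let $\varphi$ be a real analytic function of period $1$. Assume that
\[
W(t)=\sum_{n\ge0}b^{-Hn}\varphi(b^nt)
\]
is not real analytic. Let $f:[0,1]\to\R$ be a Borel function, $A\subseteq[0,1]$ a Borel set and $\nu\in\M$. Then for $\nu$-almost every $\theta$ the function $X=W(\theta+\cdot)$ satisfies \eqref{eq:PS} with $d=1$.
\end{theorem}

\begin{remark}
The classical Weierstrass function has $\varphi(t)=\cos2\pi t$. The drift $f=-W$ shows that some $\theta$ must be excluded. With $f=0$ we get $\dim W(A+\theta)=\min\{\dim A/H,1\}$ for almost every $\theta$. With $f=0$ and $A=[0,1]$ we recover the theorems of Shen~\cite{Shen} and Ren and Shen~\cite{RS} that the graph of $W$ has dimension $2-H$.
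\end{remark}

The parabolic dimension of a Bedford--McMullen carpet is computed in \cite[Lemma~3.1]{PS}. Substituting it in Theorem~\ref{thm:W} gives the following.

\begin{corollary}
Suppose that the graph of $f$ is a Bedford--McMullen carpet with $n$ columns, $m$ rows and $r(j)$ chosen rectangles in row $j$, where $\log_nm<H$. Then for $\nu$-almost every $\theta$,
\[
\dim\Gr_{[0,1]}\bigl(W(\theta+\cdot)+f\bigr)=1-H+H\log_m\sum_{j}r(j)^{\log_n(m)/H}.
\]
\end{corollary}

The next result allows arbitrary real frequencies and any dimension $d$.

\begin{theorem}\label{thm:signs}
Let $0<H<1$ and let $(\lambda_n)_{n\in\Z}$ be positive numbers with $1<\inf\lambda_{n+1}/\lambda_n\le\sup\lambda_{n+1}/\lambda_n<\infty$. Let $\eps_n,\eps_n'$ be independent and uniform on $\{-1,1\}^d$, and set
\[
X(t)=\sum_{n\in\Z}\lambda_n^{-H}\bigl(\eps_n(\cos\lambda_nt-1)+\eps_n'\sin\lambda_nt\bigr).
\]
Then for every Borel function $f:[0,1]\to\R^d$ and every Borel set $A\subseteq[0,1]$, \eqref{eq:PS} holds almost surely.
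\end{theorem}

If $\lambda_n=b^n$ with $b$ large, the law of each increment of $X$ lives on a set of dimension $O(1/\log b)$. The density estimates of the energy method are therefore unavailable.

\begin{theorem}\label{thm:proj}
Let $N\ge1$, let $E\subseteq\R^{N+1}$ be a Borel set and let $\nu\in\M$. Then for $\nu$-almost every $\theta$,
\[
\dim\{x_0+x_1\theta+\dots+x_N\theta^N:\ x\in E\}=\min\{\dim E,1\}.
\]
\end{theorem}

These three theorems are special cases of one result, for which we need some notation. Let $(\Omega,\sP)$ be a standard probability space with a sequence of measurable partitions indexed by $k\in\Z$, each refining the previous one. The elements of the $k$-th partition are the \emph{cells of level $k$}. We write $S_k(s)$ for the one containing $s$, $S^+$ for the cell of level $k-1$ containing a cell $S$ of level $k$, and $\sP_S$ for the conditional measure on $S$.

Let $(s,t)\mapsto X_s(t)$ be a bounded Borel map from $\Omega\times[0,1]^N$ to $\R^d$. Given $t,t'$, put $D(s)=X_s(t)-X_s(t')$ and
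\begin{align*}
\rho_S(t,t')&=\diam D(S),\\
\sigma_S(t,t')&=\min_{|e|=1}\iint\bigl|e\cdot(D(s)-D(s'))\bigr|\,d\sP_S(s)\,d\sP_S(s').
\end{align*}
Then $\rho_S$ is a pseudometric and $\sigma_S\le\rho_S\le\rho_{S^+}$. We assume that $\rho_{S_k(s)}(t,t')$ is measurable in $s$, as it is in all our examples.

\begin{definition}\label{def:adm}
Let $0<H\le1$. The family $X$ is \emph{$H$-admissible} if there are an integer $b\ge2$ and constants $c_0>0$, $C_0\ge1$ such that the following hold for every integer $V\ge1$, every set $\Lambda=[0,1]^N\cap(\tau+b^{-V}\Z^N)$ and every cell $S$, whose level we call $k$.
\begin{itemize}
\item[(A)] $|X_s(t)-X_s(t')|\le C_0|t-t'|^H$ for all $s,t,t'$.
\item[(B)] For distinct $t,t'\in\Lambda$ we have $\rho_S(t,t')\le C_02^{-k}$ if $k\ge0$, and $\rho_S(t,t')>c_0b^{-HV}$ if $k\le-C_0V$.
\item[(C)] If $t,t'\in\Lambda$ and $\rho_S(t,t')\le c_0b^{-HV}$, then $2\rho_S(t,t')\le\rho_{S^+}(t,t')\le C_0\sigma_S(t,t')$.
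\item[(D)] If $r\le c_0b^{-HV}$, then a subset of $\Lambda$ of $\rho_S$-diameter at most $r$ contains at most $C_0$ points whose mutual $\rho_S$-distances exceed $r/8$.
\end{itemize}
\end{definition}

The main condition is (C). It asks for some randomness at every scale, and for no density or Frostman bound.

\begin{theorem}\label{thm:main}
Let $X$ be $H$-admissible, let $E\subseteq[0,1]^N\times\R^d$ be a Borel set and let $\alpha=\dpsi(E)$. Then for $\sP$-almost every $s$,
\begin{align*}
\dim\{(t,y+X_s(t)):(t,y)\in E\}&=\min\{\alpha/H,\ \alpha+d(1-H)\},\\
\dim\{y+X_s(t):(t,y)\in E\}&=\min\{\alpha/H,\ d\}.
\end{align*}
\end{theorem}

The idea of the proof is as follows. Fix a scale $\delta$ and add Gaussian noise $\delta\xi$ to the point $y+X_s(t)$. Reveal $t$ gradually, in the order in which it is felt by larger and larger changes of $s$. The conditional expectation of $\xi$ is then a martingale bounded in $L^2$ with about $\log(1/\delta)$ steps, so most of its steps are tiny. A change of $s$ moves different parts of a measure on $E$ by different amounts. This is compatible with tiny steps only if the image measure has no peaks at scale $\delta$, or if the noisy point nearly determines $t$. Either alternative is good for the dimension.

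Theorem~\ref{thm:main} is proved in Section~\ref{sec:main}, Theorems~\ref{thm:proj} and~\ref{thm:W} in Section~\ref{sec:W}, and Theorem~\ref{thm:signs} in Section~\ref{sec:signs}.

{\bf Related work}
The graph of a Weierstrass function over an interval, without drift, was treated by Bara\'nski, B\'ar\'any and Romanowska~\cite{BBR}, Shen~\cite{Shen} and Ren and Shen~\cite{RS}. Li, Pan, Tong and Xu~\cite{LPTX} extended this to finitely smooth $\varphi$, and Liu~\cite{Liu} to all real $b>1$. Theorem~\ref{thm:W} does not contain these two extensions, and we do not know whether it holds for non-integer $b$. With an independent uniform phase in every term the energy method applies; see Hunt~\cite{Hunt}, and Lai, Lau and Zhang~\cite{LLZ} for general sets of times.

For Lebesgue measure, Theorem~\ref{thm:proj} is due to Marstrand~\cite{Mar} when $N=1$, to K\"aenm\"aki, Orponen and Venieri~\cite{KOV} and Pramanik, Yang and Zahl~\cite{PYZ} when $N=2$, and to Gan, Guo and Wang~\cite{GGW} in general. For $N=1$ and a measure $\nu$ of dimension $u$, the theorem of Ren and Wang~\cite{RW} gives the lower bound $\min\{\dim E,1,(\dim E+u)/2\}$, which is sharp if nothing else is known about $\nu$. The full value was known for small sets of directions under regularity assumptions on the set $E$; see \cite{HS,Orp,FS,Wu}. In Theorem~\ref{thm:proj} the regularity is required of $\nu$, and $E$ is arbitrary. We know of no earlier result of this kind. It has an analogue in Diophantine approximation, the extremality of friendly measures~\cite{KLW}.

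The alternative in our proof is in the spirit of Hochman's inverse theorem~\cite{Hoch} and of the high-low method~\cite{GSW}. Deducing invariance from two product structures recalls the method of Einsiedler and Katok~\cite{EK}. None of these results is used. Formula~\eqref{eq:bruijn} below is a pointwise form of de Bruijn's identity~\cite{Stam}.

\section{Dimension of the graph and the image}\label{sec:main}

Throughout this section $X$ is $H$-admissible, with $b,c_0,C_0$ as in Definition~\ref{def:adm}. We begin with the upper bounds, which follow as in \cite[Section~2]{PS}.

\begin{lemma}\label{lem:upper}
For every $s$, the two dimensions in Theorem~\ref{thm:main} are at most the stated values.
\end{lemma}

\begin{proof}[\textbf{Proof}]
By (A), the map $(t,y)\mapsto(t,y+X_s(t))$ sends a box of size $r\le1$ into a product of cubes of sides $r$ and $Cr^H$. This product is covered by one cube of side $Cr^H$, and also by $Cr^{-d(1-H)}$ cubes of side $r$. The first bound follows. The second set is a projection of the first and lies in $\R^d$.
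\end{proof}

Let $\Phi$ be the standard Gaussian density on $\R^d$. From now on $\xi$ is a standard Gaussian vector, independent of all other sources of randomness. If $Y$ is a bounded random vector, then $Z=Y+\delta\xi$ has density $p(z)=\delta^{-d}\,\E\,\Phi((z-Y)/\delta)$. Differentiating twice gives
\begin{equation}\label{eq:gamma}
I-\Cov(\xi\mid Z)=-\delta^2\,\nabla^2\log p(Z).
\end{equation}
For a symmetric matrix $\gamma$ we write $\gamma_+$ for the positive part of its largest eigenvalue. The matrix in \eqref{eq:gamma} has $\gamma_+\le1$.

The next lemma is the heart of the proof. It says that the noisy image measure has no peaks where it is much heavier than any single box.

\begin{lemma}\label{lem:key}
For all $\eps,\kappa\in(0,1)$ there is a constant $C=C(\eps,\kappa,X)$ with the following property. Let $v\ge1$ and $\delta=b^{-Hv}$. Let $\mu$ be a compactly supported probability measure on $[0,1]^N\times\R^d$ giving mass at most $\Theta$ to each box of size $b^{-v}$. Sample $s$ from $\sP$ and, independently, $(t,y)$ from $\mu$. Put
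\[
Z=y+X_s(t)+\delta\xi,\qquad \gamma=I-\Cov(\xi\mid s,Z),
\]
and let $p_s$ be the density of $Z$ given $s$. Then
\[
\Prob\bigl(\gamma_+\ge\kappa\ \text{ and }\ \delta^dp_s(Z)\ge b^{\eps v}\Theta\bigr)\le Cv^{-1/9}.
\]
\end{lemma}

We first study the effect of one small perturbation on the conditional expectation of $\xi$.

\begin{lemma}\label{lem:shear}
Let $\G\subseteq\G'$ be $\sigma$-fields and $Y,Y'$ bounded random vectors, with $\xi$ independent of $(\G',Y,Y')$. Let $0<a,\eta\le1/4$. Suppose that $Y'-Y=U+\delta A$, where $U$ is $\G$-measurable, $|A|\le a$, and $|A-A'|\le\eta$ for some $\G'$-measurable $A'$. Put $Z=Y+\delta\xi$, $Z'=Y'+\delta\xi$ and
\begin{gather*}
G=\E[\xi\mid\G,Z],\qquad G'=\E[\xi\mid\G,Z'],\qquad \widehat G=\E[\xi\mid\G',Z],\\
\Delta=\E|\widehat G|^2-\E|G|^2,\qquad \gamma=I-\Cov(\xi\mid\G,Z).
\end{gather*}
If $\E|G'|^2=\E|G|^2$, then there is a $\sigma(\G,Z)$-measurable vector $B$ such that
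\[
\E|\gamma A-B|\le C\bigl(a^2+\sqrt{\Delta+\eta}\,\bigr),
\]
where $C$ depends only on $d$.
\end{lemma}

\begin{proof}[\textbf{Proof}]
Subtracting $U$ from $Y'$ does not change $G'$, so we may take $U=0$. Let $g(z)=\E[\xi\mid\G,Z'=z]$ be the smooth version given by Bayes' formula. Write $\langle\cdot\rangle$ for conditional expectation given $(\G,Z)$. For a random vector $w$ with $|w|\le1$ set
\[
\Psi(w)=\frac{\bigl\langle(\xi+w)\,e^{-\xi\cdot w-|w|^2/2}\bigr\rangle}{\bigl\langle e^{-\xi\cdot w-|w|^2/2}\bigr\rangle}.
\]
We have $(Z+\delta u-Y')/\delta=\xi+u-A$ and $\Phi(\xi+w)=\Phi(\xi)e^{-\xi\cdot w-|w|^2/2}$. Hence Bayes' formula shows that almost surely
\[
g(Z+\delta u)=\Psi(u-A)\qquad\text{for all }u\in\R^d\text{ with }|u|\le1/2.
\]

The denominator of $\Psi$ is at least $e^{-1/2}\langle e^{|\xi|}\rangle^{-1}$. Therefore the first two derivatives of $x\mapsto\Psi(w+xw')$ are bounded by $R\|w'\|_\infty$ and $R\|w'\|_\infty^2$, as long as $|w+xw'|\le1$. Here $R=C\langle e^{2|\xi|}\rangle^{C}$, and $\E R^2$ is bounded in terms of $d$ by Jensen's inequality. The derivative of $\Psi$ at $0$ is the linear map
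\[
w\mapsto\langle w\rangle-\langle\xi\,(\xi\cdot w)\rangle+\langle\xi\rangle\langle\xi\cdot w\rangle,
\]
which sends a constant vector $u$ to $\gamma u$. We conclude that $u\mapsto g(Z+\delta u)$ is $R$-Lipschitz on $\{|u|\le1/2\}$, and that for some $\sigma(\G,Z)$-measurable $B_0$,
\begin{equation}\label{eq:expand}
|g(Z+\delta u)-B_0-\gamma u|\le Ca^2R\qquad\text{for all }|u|\le a.
\end{equation}

Now $G'=g(Z+\delta A)$. The vector $G''=g(Z+\delta A')$ is $\sigma(\G',Z)$-measurable and satisfies $\|G''-G'\|_2\le C\eta$. Since $\widehat G$ is an orthogonal projection of $\xi$,
\begin{align*}
\|G''-\widehat G\|_2^2&=\|\xi-G''\|_2^2-\|\xi-\widehat G\|_2^2\\
&\le\bigl(d-\E|G'|^2+C\eta\bigr)-\bigl(d-\E|\widehat G|^2\bigr)=\Delta+C\eta.
\end{align*}
Also $\|G-\widehat G\|_2^2=\Delta$. Thus $\|G-G'\|_2\le C\sqrt{\Delta+\eta}$. Take $u=A$ in \eqref{eq:expand} and $B=G-B_0$.
\end{proof}

\begin{proof}[\textbf{Proof of Lemma~\ref{lem:key}}]
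Let $m$ be a large integer, depending on $\eps$ and $X$, to be fixed in Step~3. We may assume that $v$ is large in terms of $\eps,\kappa,m$ and $X$. Put
\[
V=\lfloor v\rfloor,\qquad a=v^{-1/4},\qquad m'=\lceil\log_2v\rceil.
\]
We shall apply (C) and (D) only to distances bounded by a constant multiple of $a\delta$. These are smaller than $c_0b^{-HV}$. Let $k_0$ be the least multiple of $m$ with $k_0\ge C_0V$ and $C_02^{-k_0}\le a\delta$. Then $k_0\le C_1v+m$, where $C_1$ depends only on $X$.

\emph{Step 1: nested partitions.}
Let $\bar t$ be obtained by rounding $t$ down to the grid of mesh $b^{-V-\lceil\sqrt v\rceil}$, and let $\Lambda=[0,1]^N\cap(\bar t+b^{-V}\Z^N)$. There are at most $b^{N\lceil\sqrt v\rceil}$ possible sets $\Lambda$. By (A), for every $s$,
\begin{equation}\label{eq:round}
|X_s(t)-X_s(\bar t)|\le\delta/(2v).
\end{equation}

For each possible $\Lambda$ and each cell $S$ we define a set $\Lambda_S\subseteq\Lambda$ and a map $\pi_S:\Lambda\to\Lambda_S$. At levels $k\le-k_0$, let $\Lambda_S=\Lambda$ and let $\pi_S$ be the identity. At later levels, let $\Lambda_S$ be a maximal subset of $\Lambda_{S^+}$ whose mutual $\rho_S$-distances exceed $a\delta$, and let $\pi_S(\tau)$ be a point of $\Lambda_S$ that is $\rho_S$-nearest to $\pi_{S^+}(\tau)$. All choices are made by a fixed rule, so they are measurable.

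By (B), the mutual distances in $\Lambda_S$ exceed $a\delta$ at every level, and $\Lambda_S$ is a single point at level $k_0$. Moreover,
\begin{equation}\label{eq:net}
\rho_S(\tau,\pi_S\tau)\le2a\delta\qquad\text{for all }\tau\in\Lambda.
\end{equation}
Indeed, if this holds for $S^+$, then (C) gives $\rho_S(\tau,\pi_{S^+}\tau)\le a\delta$, and the move from $\pi_{S^+}\tau$ to $\pi_S\tau$ adds at most $a\delta$.

Abbreviate $S_k=S_k(s)$, $\pi_k=\pi_{S_k}$ and $t_k=\pi_k(\bar t)$. The $\sigma$-fields $\G_k=\sigma(s,\Lambda,t_k)$ increase as $k$ decreases.

\emph{Step 2: most steps of the martingale are small.}
Put
\[
j_k=\E\bigl|\E[\xi\mid\G_k,Z]\bigr|^2,\qquad \gamma_k=I-\Cov(\xi\mid\G_k,Z),\qquad \Delta_k=j_{k-m'}-j_k.
\]
The numbers $j_k$ are monotone and lie in $[0,d]$, so $\Delta_k\ge0$ and
\begin{equation}\label{eq:plateau}
\sum_k\Delta_k\le dm'.
\end{equation}

Fix $k$. Given $(s,t,y,\xi)$, sample $s'$ from $\sP_{S_k}$, and define
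\[
A_k(\tau,s')=\delta^{-1}\bigl[(X_{s'}-X_s)(\tau)-(X_{s'}-X_s)(t_k)\bigr].
\]
We apply Lemma~\ref{lem:shear} with
\begin{gather*}
Y=y+X_s(t),\qquad Y'=y+X_{s'}(t),\qquad \G=\sigma(\G_k,s'),\qquad \G'=\sigma(\G_{k-m'},s'),\\
U=(X_{s'}-X_s)(t_k),\qquad A=A_k(t,s'),\qquad A'=A_k(t_{k-m'},s').
\end{gather*}
By \eqref{eq:round} and \eqref{eq:net} we have $|A|\le3a$. By \eqref{eq:net} and (C) we have $\rho_{S_k}(\bar t,t_{k-m'})\le2^{1-m'}a\delta$, so $|A-A'|\le2/v$. Given $s$, the variable $s'$ is independent of $(t,y,\xi)$. Hence the quantities $\gamma$ and $\Delta$ of that lemma are $\gamma_k$ and $\Delta_k$. Finally, the pair $(s,s')$ is exchangeable and $t_k$ depends on it only through the common cell $S_k$. This gives $\E|G'|^2=\E|G|^2$.

We obtain a vector $B_k(s')$, which is a function of $(s,s',\Lambda,t_k,Z)$. For $\tau\in\Lambda$ define
\[
e_k(\tau)=\int\bigl|\gamma_kA_k(\tau,s')-B_k(s')\bigr|\,d\sP_{S_k}(s'),
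\]
where $t_k$ is replaced by $\pi_k(\tau)$ in each of $\gamma_k$, $A_k$ and $B_k$. (For values of $t_k$ of probability zero, set $\gamma_k=0$ and $B_k=0$.) Thus $e_k(\tau)$ is determined by $\tau$, $s$ and $Z$. Lemma~\ref{lem:shear}, \eqref{eq:round} and the bound $\E\|\gamma_k\|\le C$ give
\[
\E\,e_k(\bar t)\le C\bigl(a^2+\sqrt{\Delta_k+1/v}\,\bigr).
\]
By \eqref{eq:plateau} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:sum}
\sum_{|k|\le k_0}\E\,e_k(\bar t)\le C\sqrt{v\log v}.
\end{equation}

\emph{Step 3: counting.}
Fix $s$ and $Z$, and put $\zeta=\kappa a/(8C_0^m)$. We call the levels $k_0,k_0-m,\dots,-k_0+m$ the \emph{steps}. Say that $\tau\in\Lambda$ is \emph{good} at step $k$ if $e_k(\tau)\le\zeta$ and the matrix $\gamma_k$, evaluated at $\pi_k(\tau)$, has $(\gamma_k)_+\ge\kappa/2$.

Suppose that $\tau,\tau'\in\Lambda$ are good at step $k$ and $\pi_k(\tau)=\pi_k(\tau')$. They share the same $\gamma_k$ and $B_k$. Let $e$ be a unit eigenvector of $\gamma_k$ with eigenvalue at least $\kappa/2$, and let $D(s')=X_{s'}(\tau)-X_{s'}(\tau')$. Then
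\[
\int\bigl|e\cdot(D(s')-D(s))\bigr|\,d\sP_{S_k}(s')\le4\zeta\delta/\kappa,
\]
and hence $\sigma_{S_k}(\tau,\tau')\le8\zeta\delta/\kappa$. Applying (C) $m$ times yields $\rho_{S_{k-m}}(\tau,\tau')\le a\delta$. By \eqref{eq:net}, the images under $\pi_{k-m}$ of all good points with a given value of $\pi_k$ form a set of $\rho_{S_{k-m}}$-diameter at most $5a\delta$. By (D) with $r=8a\delta$, there are at most $C_0$ such images.

Without the assumption of goodness, \eqref{eq:net} and (C) still bound this diameter by $(4C_0^m+4)a\delta$. Repeated use of (D) then bounds the number of images by a constant $C(m)$.

Let $\mathcal L$ be the set of possible values of $\bar t$ that are good at all but at most $v^{7/8}$ steps. It is determined by $s$ and $Z$. To count its elements we choose $\Lambda$, then the set of exceptional steps, and then the values of $\pi_k$ one step at a time. Since $\pi_{k_0}$ is constant and $\pi_{-k_0}$ is the identity,
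\[
|\mathcal L|\le b^{N\lceil\sqrt v\rceil}\,(2C_0)^{2k_0/m}\,C(m)^{v^{7/8}}.
\]
We fix $m$ so that $(2C_0)^{2C_1/m}\le b^{\eps/4}$. Then $|\mathcal L|\le b^{\eps v/2}$ for large $v$.

\emph{Step 4: conclusion.}
Let $\EE$ be the event in the statement. It is determined by $(s,Z)$. By (A), the assumption on $\mu$ and the decay of $\Phi$, for every $\tau$ we have on $\EE$
\[
\Prob(\bar t=\tau\mid s,Z)=\frac{1}{\delta^dp_s(Z)}\int_{\{\bar t=\tau\}}\Phi\Bigl(\frac{Z-y-X_s(t)}{\delta}\Bigr)\,d\mu(t,y)\le Cb^{-\eps v}.
\]
Hence $\Prob(\bar t\in\mathcal L\mid s,Z)\le\kappa/4$ on $\EE$.

On $\EE$ we can also choose a unit vector $e$, depending on $(s,Z)$, with $\Var(e\cdot\xi\mid s,Z)\le1-\kappa$. Given $(s,Z)$, the conditional variances $\Var(e\cdot\xi\mid\G_k,Z)$ form a non-negative supermartingale as $k$ decreases from $k_0$, and their means are at most $1-\kappa$. By the maximal inequality, the conditional probability that one of them exceeds $1-\kappa/2$ is at most
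\[
\frac{1-\kappa}{1-\kappa/2}\le1-\frac\kappa2.
\]

So on $\EE$, with conditional probability at least $\kappa/4$, we have both $\bar t\notin\mathcal L$ and $(\gamma_k)_+\ge\kappa/2$ at every step. In that case $e_k(\bar t)>\zeta$ at more than $v^{7/8}$ steps. Comparing with \eqref{eq:sum} gives
\[
\Prob(\EE)\cdot\frac\kappa4\cdot\zeta\,v^{7/8}\le C\sqrt{v\log v}.
\]
As $\zeta$ is a constant multiple of $v^{-1/4}$, we get $\Prob(\EE)\le Cv^{-1/8}\sqrt{\log v}$.
\end{proof}

We need one more ingredient, the parabolic form of Frostman's lemma. It is Howroyd's theorem~\cite{How} applied to the metric $\max\{|t-t'|^H,|y-y'|\}$.

\begin{theorem}[Frostman's lemma]\label{thm:frostman}
If $E$ is a Borel set and $0<\beta<\dpsi(E)$, then there are a probability measure $\mu$ on a compact subset of $E$ and a constant $C_\mu$ such that every box of size $r\le1$ has mass at most $C_\mu r^\beta$.
\end{theorem}

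\begin{proof}[\textbf{Proof of Theorem~\ref{thm:main}}]
By Lemma~\ref{lem:upper} only the lower bounds remain, and we may assume that $\alpha>0$. Take $\beta<\alpha$ and $\mu$ as in Theorem~\ref{thm:frostman}, and let $\eps\in(0,1)$. Sample $s$ and $(t,y)$ as in Lemma~\ref{lem:key}, and put $Y=y+X_s(t)$ and $\delta_v=b^{-Hv}$. For a large integer $n$ let $v_1=n/H$, so that $\delta_{v_1}=b^{-n}$. We treat the two statements together, with the following notation.
\begin{itemize}
\item For the graph, $v_0=n$ and $\mu'$ is the restriction of $\mu$ to $J\times\R^d$, where $J$ is the $b$-adic cube of side $b^{-n}$ containing $t$.
\item For the image, $v_0=\eps n$ and $\mu'=\mu$.
\end{itemize}
Let $\lambda$ be the image of $\mu'$ under $(t',y')\mapsto y'+X_s(t')$, and set
\[
p_\delta(z)=\delta^{-d}\int\Phi\Bigl(\frac{z-x}\delta\Bigr)\,d\lambda(x),\qquad
\omega(\delta)=\int e^{-|Y-x|^2/\delta^2}\,d\lambda(x).
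\]
Our aim is an upper bound for $\omega(b^{-n})$.

Write $\E_\xi$ and $\Prob_\xi$ for integration over $\xi$ alone. Put
\[
L(\delta)=\E_\xi\log p_\delta(Y+\delta\xi),\qquad \gamma=-\delta^2\nabla^2\log p_\delta(Y+\delta\xi).
\]
The inequality $|x+x'|^2/2\le|x|^2+|x'|^2$ gives
\begin{equation}\label{eq:lowerp}
\delta^dp_\delta(Y+\delta\xi)\ge(2\pi)^{-d/2}e^{-|\xi|^2}\omega(\delta).
\end{equation}
Also $\E_\xi\,p_\delta(Y+\delta\xi)=p_{\sqrt2\delta}(Y)\le\delta^{-d}\omega(2\delta)$. By these two bounds and Jensen's inequality,
\begin{equation}\label{eq:sandwich}
\log\omega(\delta)-C\le L(\delta)+d\log\delta\le\log\omega(2\delta).
\end{equation}
The heat equation $\partial_\delta p_\delta=\delta\tr\nabla^2p_\delta$ and Gaussian integration by parts yield
\begin{equation}\label{eq:bruijn}
\delta L'(\delta)=\E_\xi\bigl[\delta^2|\nabla\log p_\delta(Y+\delta\xi)|^2-2\tr\gamma\bigr]\ge-2d\,\E_\xi\gamma_+.
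\end{equation}
Differentiation under the expectation is allowed because $\lambda$ has compact support.

Let $\EE_v$ be the event that, for $\delta=\delta_v$, we have $\gamma_+\ge\eps$ and $\delta^dp_\delta(Y+\delta\xi)\ge C_\mu b^{(\eps-\beta)v}$. We apply Lemma~\ref{lem:key} to the normalization of $\mu'$, use \eqref{eq:gamma}, and in the case of the graph average over $J$. This gives $\Prob(\EE_v)\le C(\eps)v^{-1/9}$. By Markov's inequality,
\begin{equation}\label{eq:BC}
\int_{v_0}^{v_1}\Prob_\xi(\EE_v)\,dv\le\eps n
\end{equation}
holds with probability at least $1-C(\eps)n^{-1/9}$. By the Borel--Cantelli lemma, almost surely it holds for $n=n_i:=\lceil(1+\eps)^i\rceil$ and all large $i$. We fix such an $n$. In the rest of the proof $C$ does not depend on $\eps$, and $n$ is large in terms of $\eps$.

Call $v\in[v_0,v_1]$ \emph{heavy} if $\omega(\delta_v)>b^{(2\eps-\beta)v}$. For heavy $v$, \eqref{eq:lowerp} shows that the second condition in $\EE_v$ holds unless $|\xi|^2>\frac12\eps v\log b$. This exception has probability at most $\eps$. Therefore
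\begin{equation}\label{eq:heavy}
\E_\xi\gamma_+\le2\eps+\Prob_\xi(\EE_v)\qquad\text{for heavy }v.
\end{equation}

Let $v_*$ be the largest $v\in[v_0,v_1]$ that is not heavy, or $v_*=v_0$ if there is none. For the graph, (A) and the Frostman bound give $\omega(\delta_n)\le Cb^{-\beta n}$, so $v_0$ is not heavy. For the image, $\omega(\delta_{v_0})\le1=b^{-\beta v_0+\beta\eps n}$. In both cases
\[
\omega(\delta_{v_*})\le b^{-\beta v_*+C\eps n}.
\]
Integrate \eqref{eq:bruijn} from $\delta=b^{-n}$ to $\delta=\delta_{v_*}/2$, and use \eqref{eq:heavy}, \eqref{eq:BC} and \eqref{eq:sandwich}. We obtain
\[
\omega(b^{-n})\le b^{C\eps n}\Bigl(\frac{b^{-n}}{\delta_{v_*}}\Bigr)^d\omega(\delta_{v_*})\le b^{C\eps n}\,b^{-\beta v_*-d(n-Hv_*)}.
\]
If $\delta_{v_*}/2\le b^{-n}$, the same bound follows from the monotonicity of $\omega$.

The exponent is affine in $v_*$. Since $v_*\in[n,n/H]$ for the graph and $v_*\in[0,n/H]$ for the image,
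\[
\lambda\bigl(\{x:|x-Y|\le b^{-n}\}\bigr)\le e\,\omega(b^{-n})\le b^{-(\chi-C\eps)n},
\]
where $\chi=\min\{\beta/H,\beta+d(1-H)\}$ for the graph and $\chi=\min\{\beta/H,d\}$ for the image.

By Fubini's theorem, for almost every $s$ there is a set $E_0\subseteq E$ of positive $\mu$-measure on which this bound holds for all $n=n_i$ with $i\ge i_0$. Consider the image of $\mu|_{E_0}$ on the graph, or on the image. A set of diameter $r\in(b^{-n_{i+1}},b^{-n_i}]$ meets at most $2^N$ of the cubes $J$ in the first case. In both cases it has mass at most $Cr^{(\chi-C\eps)/(1+\eps)}$, for small $\eps$. The mass distribution principle bounds the dimension from below by this exponent. Letting $\eps\to0$ and $\beta\to\alpha$ along sequences finishes the proof.
\end{proof}

\section{Projections and Weierstrass functions}\label{sec:W}

We first describe the cells attached to a measure $\nu\in\M$. They depend on a large integer $\ell$. At levels $k\le0$ the only cell is $\Omega$. Each cell $S$ comes with an affine map $\psi_S$ of $\R$, of ratio $\pm r_S$, and $\psi_\Omega$ is the identity. The random variable $\theta=\theta(s)$ will have law $\nu$.

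If $\nu$ is self-similar, let $\Omega$ be the coding space with its Bernoulli measure and let $\theta$ be the coding map. The cells of level $k\ge1$ are the cylinders of length $k\ell$, and $\psi_S$ is the corresponding composition of similarities.

If $\nu$ is Ahlfors regular with exponent $u$, we use Christ's theorem~\cite{Christ}. For some $\varrho<1$ it gives nested partitions of a set $\Omega$ of full measure, whose $j$-th generation consists of sets of diameter at most $C\varrho^j$ and measure at least $c\varrho^{ju}$. Let $\sP=\nu$ and $\theta(s)=s$. The cells of level $k\ge1$ are the sets of generation $k\ell$, and $\psi_S$ has ratio $\varrho^{k\ell}$ with $\psi_S(0)\in S$.

In both cases there are $0<\varrho_1\le\varrho_2<1$ such that
\begin{equation}\label{eq:ratio}
\varrho_1^\ell\le r_S/r_{S^+}\le\varrho_2^\ell\qquad\text{at levels }k\ge1.
\end{equation}
The sets $\psi_S^{-1}(\theta(S))$ lie in a fixed bounded interval. The laws of $\psi_S^{-1}(\theta)$ under $\sP_S$, and all their weak limits, have infinite support. Indeed, they all equal $\nu$ in the first case, and they satisfy a uniform Frostman bound in the second.

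For a polynomial $P$, let $\|P\|$ be the largest modulus of a non-constant coefficient. By compactness, for polynomials of degree at most $M$,
\begin{equation}\label{eq:norms}
\diam P(\theta(S))\asymp\iint|P(\theta(s))-P(\theta(s'))|\,d\sP_S(s)\,d\sP_S(s')\asymp\|P\circ\psi_S\|,
\end{equation}
where $\asymp$ means equality up to factors that depend only on $M$ and $\nu$. The map $\psi_{S^+}^{-1}\circ\psi_S$ has a bounded translation part. Hence \eqref{eq:ratio} gives, at levels $k\ge1$,
\begin{equation}\label{eq:contract}
c\varrho_1^{M\ell}\|P\circ\psi_{S^+}\|\le\|P\circ\psi_S\|\le C\varrho_2^\ell\|P\circ\psi_{S^+}\|.
\end{equation}
Given $M$, we fix $\ell$ so large that $\diam P(\theta(S))\le\frac14\diam P(\theta(S^+))$ for all these polynomials and cells.

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:proj}}]
Let $X_s(t)=t_1\theta+\dots+t_N\theta^N$ for $t\in[0,1]^N$, and take $H=d=1$, $b=2$ and $M=N$. Condition (A) is clear. By \eqref{eq:norms} we have $\rho_\Omega(t,t')\asymp|t-t'|$, and by the choice of $\ell$ we have $\rho_S\le4^{-k}\rho_\Omega$ at levels $k\ge0$. This gives (B). If $c_0$ is small, distinct points of $\Lambda$ can satisfy the hypothesis of (C) only at levels $k\ge1$. There (C) follows from \eqref{eq:norms}, \eqref{eq:contract} and the choice of $\ell$. Condition (D) holds because $\rho_S$ comes from a norm on $\R^N$.

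Thus $X$ is $1$-admissible. For $H=1$ the parabolic dimension is the Hausdorff dimension. Cut $E$ into countably many pieces on which $(x_1,\dots,x_N)$ lies in a unit cube, translate each piece, and apply Theorem~\ref{thm:main} with $y=x_0$.
\end{proof}

We turn to the Weierstrass function. Although $W$ is rough, the difference of two translates by $b$-adic rationals is analytic. The next lemma shows that these differences vanish to bounded order. It is a form of the non-degeneracy condition of Ren and Shen~\cite{RS}, and we include a direct proof.

\begin{lemma}\label{lem:nondeg}
Let $W$ be as in Theorem~\ref{thm:W}. There are integers $n_0,M\ge1$ and a constant $c>0$ with the following property. Let $n\ge n_0$, let $p$ be an integer not divisible by $b$, let $u\in\R$, and put
\[
F(x)=b^{Hn}\bigl(W(b^{-n}(x+u+p))-W(b^{-n}(x+u))\bigr).
\]
Then $\max_{1\le j\le M}|F^{(j)}(0)|\ge c$ and $\sup_\R|F^{(M+1)}|\le1/c$.
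\end{lemma}

\begin{proof}[\textbf{Proof}]
The terms of $W$ of index at least $n$ cancel in $F$, so
\[
F'(x)=\sum_{j=1}^nb^{-(1-H)j}\bigl[\varphi'(b^{-j}(x+u+p))-\varphi'(b^{-j}(x+u))\bigr].
\]
These functions are holomorphic and uniformly bounded on a fixed strip around $\R$. This bounds each derivative of $F$ uniformly.

If no $n_0$, $M$ and $c$ give the lower bound, there is a sequence of such functions with $n\to\infty$ and $F^{(j)}(0)\to0$ for every $j\ge1$. Pass to a subsequence along which $u$ and $p$ converge modulo $b^j$ for every $j$, to $u_j$ and $p_j$. These limits are consistent in $j$, and $b$ does not divide the integers $p_j$. The limit of $F'$ is analytic and vanishes to infinite order at $0$. Hence
\[
\sum_{j\ge1}b^{-(1-H)j}\bigl[\varphi'(b^{-j}(x+u_j+p_j))-\varphi'(b^{-j}(x+u_j))\bigr]=0\qquad\text{for all }x\in\R.
\]

This is a uniformly convergent series of periodic functions. Let $q$ be an integer not divisible by $b$, and let $m\ge1$. Only the terms with $j\ge m$ contain the frequency $qb^{-m}$. Taking the Fourier--Bohr coefficient at this frequency and dropping non-zero factors, we get
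\[
\bigl(e^{2\pi iqp_m/b^m}-1\bigr)\sum_{l\ge0}b^{Hl}\widehat\varphi(qb^l)=0.
\]
If $b^m$ divided $qp_m$ for all $m$, then comparing prime factors would show that $b$ divides $p_m$ for large $m$. This is false, so the sum over $l$ vanishes for every such $q$. Consequently, for all $m\ge0$,
\[
\widehat W(qb^m)=\sum_{l\le m}b^{H(l-m)}\widehat\varphi(qb^l)=-\sum_{l>m}b^{H(l-m)}\widehat\varphi(qb^l).
\]
Since $\widehat\varphi$ decays exponentially, so does $\widehat W$. Then $W$ is real analytic, a contradiction.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:W}}]
Take $n_0$ and $M$ from Lemma~\ref{lem:nondeg}. Fix $\ell$ as above, and large enough that $\varrho_2^{\ell H}\le1/2$. Cut $[0,1]$ into intervals of length $b^{-n_0}$. Both notions of dimension are stable under finite unions and under affine changes of time. By Theorem~\ref{thm:main}, applied to the pieces of $\Gr_A(f)$, it therefore suffices to show that
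\[
X_s(t)=W(\theta(s)+t_0+b^{-n_0}t),\qquad t\in[0,1],
\]
is $H$-admissible for every $t_0$. The function $W$ is $H$-H\"older, which gives (A). It also gives $\rho_S\le Cr_S^H$, and hence the first half of (B).

Let $t,t'$ be distinct points of $\Lambda$. Then $b^{-n_0}(t-t')=pb^{-n}$, where $b$ does not divide $p$ and $n_0\le n\le V+n_0$. Put $w_S=b^nr_S$. On the cell $S$, the function $D(s)=X_s(t)-X_s(t')$ equals
\[
b^{-Hn}F\bigl(\pm w_S\,\psi_S^{-1}(\theta(s))\bigr)
\]
for some $F$ as in Lemma~\ref{lem:nondeg}. If $w_S\le1$, Taylor's formula gives a polynomial $P_S$ of degree at most $M$ with
\begin{equation}\label{eq:taylor}
\|P_S\circ\psi_S\|\ge cb^{-Hn}w_S^M,\qquad \sup_{s\in S}|D(s)-P_S(\theta(s))|\le Cw_S\|P_S\circ\psi_S\|.
\end{equation}

Let $w_1\in(0,1)$ be a small constant. If $w_S>w_1$, then by \eqref{eq:ratio} the cell $S$ contains a cell $S'$ with $\varrho_1^\ell w_1\le w_{S'}\le w_1$. By \eqref{eq:taylor} and \eqref{eq:norms},
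\[
\rho_S(t,t')\ge\rho_{S'}(t,t')\ge c(w_1)\,b^{-HV}.
\]
We choose $c_0<c(w_1)$. Since $w_\Omega\ge1$, the second half of (B) follows. Moreover, the inequality $\rho_S(t,t')\le c_0b^{-HV}$ now forces $w_S\le w_1$. In particular $S$ then has level at least $1$, and $w_{S^+}\le\varrho_1^{-\ell}w_1$.

To prove (C), apply \eqref{eq:taylor} to $S^+$. By \eqref{eq:norms}, \eqref{eq:contract} and the choice of $\ell$, the polynomial $P_{S^+}(\theta)$ satisfies the two inequalities of (C), with $4$ in place of $2$. The three quantities involved are at least $c(\ell)\|P_{S^+}\circ\psi_{S^+}\|$. Replacing the polynomial by $D$ changes each of them by at most $C\varrho_1^{-\ell}w_1\|P_{S^+}\circ\psi_{S^+}\|$. So (C) holds if $w_1$ is small enough.

To prove (D), fix a point $t'$ in a subset of $\Lambda$ of $\rho_S$-diameter at most $r\le c_0b^{-HV}$. For each $t$ in that subset, \eqref{eq:taylor} and \eqref{eq:norms} show that $D$ is within $Cw_1r$ on $S$ of a polynomial $P(\theta)$ with $\|P\circ\psi_S\|\le Cr$. If $w_1$ is small, points more than $r/8$ apart give polynomials at least $cr$ apart in this norm. Polynomials of degree at most $M$, modulo constants, form a space of dimension $M$. Hence the number of such points is bounded.
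\end{proof}

\section{Lacunary series with random signs}\label{sec:signs}

Here the cells are ordered in the opposite way: the high frequencies are fixed, and the low ones are resampled.

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:signs}}]
Let $\Omega$ be the space of signs, take $b=2$, and let $B\ge2$ be a large constant. A cell $S$ of level $k$ is obtained by fixing all signs with $\lambda_n\ge B^{-k}$. Put $L=B^{-k}$ and $h=|t-t'|$, and consider the sum
\[
\sum_{n:\ \lambda_n<L}\lambda_n^{-H}\,\bigl|e^{i\lambda_nt}-e^{i\lambda_nt'}\bigr|.
\]
Summing geometric series shows that it is at most a constant times $\min\{h^H,hL^{1-H}\}$. The term with the largest $\lambda_n<\min\{L,1/h\}$ is at least a constant times the same quantity. Now $\rho_S$ is at most a constant times this sum. By Khintchine's inequality, $\sigma_S$ is at least a constant times its largest term. Therefore
\begin{equation}\label{eq:signs}
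\rho_S(t,t')\asymp\sigma_S(t,t')\asymp\min\{h^H,\ hL^{1-H}\},
\end{equation}
with constants that do not depend on $B$. The same summation with $L=\infty$ gives (A).

Distinct points of $\Lambda$ have $h\ge2^{-V}$, so (B) follows from \eqref{eq:signs} once $B^{1-H}\ge2$. If $c_0$ is small in terms of $B$, then for such points $\rho_S(t,t')\le c_0 2^{-HV}$ forces $hL\le1/B$. In that case the second term is the minimum in \eqref{eq:signs} for both $S$ and $S^+$, and so
\[
\rho_{S^+}(t,t')\asymp B^{1-H}\rho_S(t,t')\asymp B^{1-H}\sigma_S(t,t').
\]
This gives (C) for large $B$. On the sets that occur in (D), $\rho_S$ is comparable to $L^{1-H}|t-t'|$, so (D) holds as well. Theorem~\ref{thm:main} with $E=\Gr_A(f)$ completes the proof.
\end{proof}

\end{document}
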